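\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\bb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}

\begin{document}
\title[A criterion for adjoint linear systems]{The criterion $\sum 1/c_d<1$\\ for freeness of adjoint linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a nef and big divisor on a smooth complex projective $n$-fold $X$, with $L^d\cdot Z\ge c_d^{\,d}$ for all $d$-dimensional subvarieties $Z$ through a point $x$, where $0<c_1\le\dots\le c_n$. We show that $|K_X+L|$ is free at $x$ if $\sum 1/c_d<1$, and that this condition is optimal up to a constant factor for sequences of at most quadratic growth.
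\end{abstract}

\maketitle

\section{Introduction}

The main result of this paper is the following criterion:
\smallskip

\noindent{\em Let $X$ be a smooth complex projective variety of dimension $n$, let $L$ be a nef and big divisor and let $x\in X$. Suppose that $L^d\cdot Z\ge c_d^{\,d}$ for every subvariety $Z\ni x$ of dimension $d>0$, where $0<c_1\le\dots\le c_n$ and}
$$\frac1{c_1}+\frac1{c_2}+\dots+\frac1{c_n}<1.$$
{\em Then $x$ is not a base point of $|K_X+L|$.}
\medskip

The problem of finding the weakest conditions of this kind comes from Fujita's conjecture that $|K_X+mA|$ is free for $A$ ample and $m\ge n+1$. The stronger, numerical form of the conjecture predicts that it is enough to have $L^n>n^n$ and $L^d\cdot Z\ge n^d$ (cf. \cite{Fu}, \cite{Ka}). For surfaces this follows from Reider's theorem (\cite{Re}); for threefolds it is due to Kawamata and Helmke (\cite{Ka}, \cite{He}), after work of Ein--Lazarsfeld and Fujita (\cite{EL}, \cite{Fu}). In any dimension, Angehrn and Siu (\cite{AS}) obtained a bound quadratic in $n$, and Koll\'ar (\cite[Thm. 5.8]{Ko}) refined their result to the condition $\sum d/c_d\le 1$. The bound in Fujita's conjecture was then lowered by Heier (\cite{Hei}) and by Ghidelli--Lacini (\cite{GL}), and Han (\cite{Ha}) recently made it linear. At very general points, Ein, K\"uchle and Lazarsfeld (\cite{EKL}) showed that $c_d=2nd$ suffices for birationality.

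Our criterion removes the weights $d$ from Koll\'ar's condition. Its special case $c_1=\dots=c_{n-1}=n<c_n$ is the numerical Fujita conjecture. If the sum is less than $1/2$, we also obtain separation of points. In particular, a bound $c_d$ of order $d\log n$ at very general points makes $|K_X+L|$ birational, and in \S\ref{examples} we show that the factor $\log n$ is necessary. We prove nothing about tangent vectors, and we do not claim that the constant $1/2$ is sharp.
\medskip

As in \cite{AS}, we cut down log canonical centres until only $x$ is left. The usual loss in this process comes from the singularities of the centres at $x$. To avoid it, we work with all the flags of a space of sections at once. Flag varieties are complete, so if the associated pairs are all log canonical at $x$, then they are all log canonical near $x$, and we can test them at a general point of the centre. The test shows that the divisors used at the earlier steps keep contributing at every later step (Lemma \ref{key}), so that the costs of the steps telescope.

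The bookkeeping is modelled on Helmke's (\cite{He}). Averages over bases were introduced in K-stability by Fujita--Odaka (\cite{FO}), and their successive refinement by Abban--Zhuang (\cite{AZ}). The counting of leading exponents comes from the theory of Okounkov bodies (\cite{LM}). I also recall that a proof of freeness for $m\ge n+1$ was announced by OpenAI in 2026, in which an exponential average of vanishing orders is minimized over valuations and the minimizer is perturbed at a general point of its centre. I have not been able to check this recollection against a text, but I claim as new neither that case of the criterion nor the idea of such a perturbation.
\medskip

\noindent{\bf Notation and conventions.}
The ground field is $\mathbb C$, subvarieties are closed and irreducible, and $0\in\N$. A divisorial valuation is a positive rational multiple of $\ord_E$, for a prime divisor $E$ over $X$. Its log discrepancy with respect to a $\Q$-divisor $B$ is written $A_B(v)$. We also use the trivial valuation, which has centre $X$ and log discrepancy $0$.

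Let $\mathfrak c$ be a formal product of nonzero ideals with rational exponents $\ge0$. We say that $(X,B,\mathfrak c)$ is log canonical (lc) at $x$ if $A_B(v)\ge v(\mathfrak c)$ for all divisorial $v$ whose centre contains $x$. If equality holds, $v$ is an {\em lc place} and its centre is an {\em lc centre}. The base ideal of a space of sections $F$ is denoted by $\bb(F)$. By Bertini's theorem, replacing $\bb(F)$ with the average of sufficiently many general divisors of $F$ preserves log canonicity at $x$, and lc places remain lc places.

\section{The criterion}

Let $X$ be a smooth projective variety of dimension $n\ge1$. Fix real numbers $0<c_1\le\dots\le c_n$ and set $\sigma:=\sum_{d=1}^n1/c_d$. A point $x\in X$ is called {\em good} for a $\Q$-divisor $L$ if $L^d\cdot Z\ge c_d^{\,d}$ for every subvariety $Z\ni x$ of dimension $d>0$. Here is the complete statement of our result.

\begin{thm}\label{main}
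Let $L$ be a nef and big divisor on $X$.
\begin{enumerate}
\item[(i)] If $\sigma<1$, then no good point is a base point of $|K_X+L|$.
\item[(ii)] If $\sigma<1/2$, then $|K_X+L|$ separates any two distinct good points. If moreover a very general point is good, then $|K_X+L|$ gives a birational map.
\end{enumerate}
\end{thm}

Three known results on log canonical pairs will be needed. In all of them $B$ is an effective $\Q$-divisor.

\begin{thm}[Semicontinuity]\label{semi}
Let $T$ be a variety and let $\mathfrak c$, $\mathfrak c'$ be formal products of ideals on $X\times T$ whose restrictions $\mathfrak c_\tau$, $\mathfrak c'_\tau$ are nonzero for all $\tau\in T$. Then:
\begin{enumerate}
\item[(i)] the set of $(y,\tau)\in X\times T$ such that $(X,B,\mathfrak c_\tau)$ is not lc at $y$ is closed;
\item[(ii)] if $(X,B,\mathfrak c_\tau)$ is lc at $x$ for all $\tau$, then the log canonical threshold at $x$ of $\mathfrak c'_\tau$ with respect to $(X,B,\mathfrak c_\tau)$ takes finitely many values, all in $\Q_{\ge0}\cup\{\infty\}$.
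\end{enumerate}
\end{thm}
\begin{proof}
Stratify $T$ so that there is a simultaneous log resolution over each stratum. This gives (ii), and shows that the set in (i) is constructible. After clearing denominators, (i) is the semicontinuity of the log canonical threshold; see \cite[\S9.5.D]{La}.
\end{proof}

\begin{thm}[Koll\'ar--Kov\'acs]\label{strata}
Let $U$ be smooth and quasi-projective and let $(U,B)$ be lc. Let $E$ be an lc place with centre $Z$ and let $Z'\subsetneq Z$ be an lc centre. Then there are a crepant dlt model $(Y,B_Y)\to(U,B)$, on which $E$ is a divisor, and an lc centre $S\subset E$ of $(Y,B_Y)$ whose image is $Z'$.
\end{thm}
\begin{proof}
Extract $E$ by \cite[Cor. 1.4.3]{BCHM} and take a dlt model by \cite[Thm. 3.1]{KK}. By \cite[Thm. 1.7]{KK}, given two lc centres of $(Y,B_Y)$, each component of the intersection of their images is the image of an lc centre contained in the first one. Apply this to $E$ and to an lc centre with image $Z'$.
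\end{proof}

\begin{thm}[Koll\'ar, de Fernex--Ein--Musta\c t\u a]\label{initial}
Let $f,f'\in\mathcal O_{X,x}$ and let $E$ be a divisor with centre $x$ that computes the log canonical threshold of $f$ at $x$. If $\ord_E(f-f')>\ord_E(f)$, then $f$ and $f'$ have the same log canonical threshold at $x$.
\end{thm}
\begin{proof}
This is \cite[Thm. 1.4]{dFEM} for principal ideals.
\end{proof}

Theorem \ref{main} will follow by Nadel vanishing from the next statement.

\begin{prop}\label{centre}
Let $L$ be an ample $\Q$-divisor, let $x$ be good for $L$, and let $B$ be an effective $\Q$-divisor such that $(X,B)$ is klt at $x$. For every rational $t>\sigma$ there is an effective $D\sim_{\Q}tL$ such that $(X,B+D)$ is lc at $x$ and $\{x\}$ is an lc centre.
\end{prop}

The statement is unchanged if we multiply $L$ and the $c_d$ by a positive integer and divide $t$ by it. So, until the end of its proof, $L$ is very ample. Fix $s_0\in H^0(X,L)$ with $s_0(x)\ne0$ and let $H$ be its divisor. Dividing by $s_0^m$, we regard $V_m:=H^0(X,mL)$ as a space of functions on $X\setminus H$, so that $V_0\subset V_1\subset\cdots$. The {\em degree} of a function $f$ is the least $k$ such that $f\in V_k$. No valuation considered below has centre contained in $H$.

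For a subvariety $W\ni x$, let $I_m(W)\subset V_m$ be the subspace of functions vanishing on $W$, and put
$$h_W(m):=\dim V_m/I_m(W),\qquad N_W(m):=\sum_{k=0}^{m-1}h_W(k).$$
Since $h_W$ is eventually a polynomial of degree $\dim W$, we have
\begin{equation}\label{hilbert}
\lim_{m\to\infty}\frac{m\,h_W(m)}{N_W(m)}=\dim W+1.
\end{equation}

\subsection*{Flags}
The {\em steps} of a valuation $v$ in $V_m$ are the subspaces $\{f: v(f)\ge a\}$, $a\in\R$, including the zero subspace. Let $a_0\le a_1\le\cdots$ be the values of $v$ on $V_m\setminus\{0\}$, each repeated as many times as the dimension of the corresponding graded piece. A complete flag $F=(V_m=F^0\supset F^1\supset\cdots)$ is {\em adapted} to $v$ if every step of $v$ is one of the $F^k$. Writing $h=h_W(m)$ and $N=N_W(m)$, we set
$$\bb_{W,m}(F):=\prod_{k<h}\bb(F^k)^{1/N},\qquad S_{W,m}(v):=\frac1N\sum_{k<h}a_k.$$
The subspace $\{v>a_k\}$ has codimension $>k$, while $\{v\ge a_k\}$ has codimension $\le k$. Therefore
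\begin{equation}\label{adapted}
v(\bb_{W,m}(F))\le S_{W,m}(v),\quad\text{with equality if $F$ is adapted to $v$.}
\end{equation}

\subsection*{Perturbations}
Let $v=\ord_E$, where $E$ is a prime divisor on a birational model $Y$. Let $S\subsetneq E$ be a subvariety such that $Y$ and $E$ are smooth at its generic point. Choose regular parameters $w,z_1,\dots,z_e$ of $\mathcal O_{Y,S}$, with $E=\{w=0\}$. For rational $\eps>0$, let $v_\eps$ be the monomial valuation with $v_\eps(w)=1$ and $v_\eps(z_i)=\eps$. It is divisorial.

For $f\neq0$, let $b(f)$ be the order along $S$ of the restriction of $f/w^{v(f)}$ to $E$. The pair $(v,b)$ is a valuation with values in $\mathbb Z^2$, ordered lexicographically, so it takes finitely many values on $V_m\setminus\{0\}$. For $\eps$ small we thus have $\eps b<1$ on $V_m\setminus\{0\}$, and hence
\begin{equation}\label{perturb}
v_\eps(f)=v(f)+\eps\, b(f).
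\end{equation}
In particular, {\em every step of $v$ in $V_m$ is then a step of $v_\eps$.}

Suppose now that the centre $Z$ of $v$ has dimension $d>0$. Take for $Y$ a log resolution of $(X,B)$ on which $E$ is a divisor. Let $y\in E$ be a general point and let $z\in Z$ be its image. Then $Z$ is smooth at $z$, the map $E\to Z$ is smooth at $y$, and no component of the crepant pull-back of $B$ other than $E$ passes through $y$. Let $z_1,\dots,z_d$ be pull-backs of functions that restrict to local coordinates of $Z$ at $z$, and let $S$ be given near $y$ by $w=z_1=\dots=z_d=0$. We call the resulting $v_\eps$ a {\em general perturbation} of $v$. Its centre on $X$ is $z$, and
\begin{equation}\label{discrepancy}
A_B(v_\eps)=A_B(v)+\eps d.
\end{equation}
If $v$ is trivial, we take $Y=E=Z=X$ and omit $w$, so that $v_\eps=\eps\ord_z$. Formulas (\ref{perturb}) and (\ref{discrepancy}) still hold.

It is essential that in the following estimate $m$ does not depend on $v$.

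\begin{lem}\label{key}
Let $0<\eta<1$ and let $W\ni x$ be a subvariety. Every sufficiently large $m$ has the following property. Let $v$ be trivial or of the form $\ord_E$, with centre $Z$ of dimension $d>0$. Assume that $x\in Z\subseteq W$ and that $I_m(W)$ is a step of $v$. Then a general perturbation of $v$ satisfies, for $\eps$ small,
$$S_{W,m}(v_\eps)\ge S_{W,m}(v)+\eps(1-\eta)\,d\,c_d.$$
\end{lem}
\begin{proof}
Set $q:=\lceil c_d^{\,d}\rceil$, so that $q\le L^d\cdot Z$. A general projection maps $Z$ birationally onto a hypersurface of degree $L^d\cdot Z$ in $\pp^{d+1}$. Hence, for $k\ge q$,
$$h_Z(k)\ge\sum_{i=0}^{q-1}\binom{k-i+d}{d}\ge \frac{c_d^{\,d}(k-q)^d}{d!}.$$
So we can fix an integer $l>n$, depending only on $\eta$ and $c_1,\dots,c_n$, such that
\begin{equation}\label{uniform}
\bigl(d!\,h_Z(l-d)\bigr)^{1/d}\ge c\,l,\qquad\text{where } c:=(1-\eta/2)c_d.
\end{equation}

Complete $w,z_1,\dots,z_d$ to local coordinates at $y$ by functions $u_1,u_2,\dots$. Order the monomials $w^az^\beta u^\gamma$ first by $a$, then by $|\beta|:=\sum\beta_i$, and then lexicographically. Let $\nu(f)=(a,\beta,\gamma)$ be the exponent of the least monomial in the Taylor series of $f\neq 0$. Then $\nu$ is additive on products, $a=v(f)$ and $|\beta|=b(f)$. On a finite-dimensional space of functions, the number of values of $\nu$ equals the dimension.

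By assumption $I_m(W)=\{f\in V_m: v(f)\ge\alpha\}$ for some $\alpha$. Intersecting with $V_k$, we get the same description of $I_k(W)$ for all $k\le m$. Hence the set
$$\Gamma_k:=\{\nu(f): f\in V_k,\ v(f)<\alpha\}$$
has $h_W(k)$ elements for $k\le m$. By (\ref{perturb}),
\begin{equation}\label{difference}
S_{W,m}(v_\eps)-S_{W,m}(v)=\frac{\eps}{N_W(m)}\sum_{(a,\beta,\gamma)\in\Gamma_m}|\beta|.
\end{equation}

If $f\in V_k$ does not vanish on $Z$, then its restriction to $E$ is a nonzero series in $z_1,\dots,z_d$ alone, so $\nu(f)=(0,\beta,0)$. These $\beta$ form a set $G_k\subset\N^d$ with $h_Z(k)$ elements. Since $L$ is very ample, $G_1$ contains $0$ and the unit vectors. Therefore $G_l\supseteq G_{l-d}+\{0,1\}^d$.

Fix $(a,\gamma)$, and consider the slices $P_k:=\{\beta:(a,\beta,\gamma)\in\Gamma_k\}$ and the numbers $\rho_k:=(d!\,\#P_k)^{1/d}$. Multiplication of functions gives $P_k+G_l\subseteq P_{k+l}$ for $k+l\le m$. Writing $Q:=[0,1]^d$, we deduce
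$$(P_k+Q)+(G_{l-d}+Q)\subseteq P_{k+l}+Q.$$
If $P_k\ne\emptyset$, the Brunn--Minkowski inequality and (\ref{uniform}) give $\rho_{k+l}\ge\rho_k+cl$. So, whether or not $P_k$ is empty,
$$\rho_{k+l}^{d+1}\ge\rho_k^{d+1}+(d+1)\,c\,l\,\rho_k^d.$$
Adding these inequalities for $k=m-l,m-2l,\dots$, we obtain
\begin{equation}\label{telescope}
\rho_m^{d+1}\ge(d+1)!\,c\,l\sum_{1\le i\le m/l}\#P_{m-il}.
\end{equation}
Among subsets of $\R_{\ge0}^d$ of volume $\#P_m$, the integral of the sum of the coordinates is smallest on the simplex where this sum is $\le\rho_m$. Applying this to $P_m+Q$, we find
$$\sum_{\beta\in P_m}\Bigl(|\beta|+\frac d2\Bigr)\ge\frac{d}{(d+1)!}\,\rho_m^{d+1}.$$
We combine this with (\ref{telescope}) and sum over all $(a,\gamma)$:
$$\sum_{(a,\beta,\gamma)\in\Gamma_m}|\beta|\ \ge\ d\,c\,l\sum_{1\le i\le m/l}h_W(m-il)-\frac d2\,h_W(m).$$
The right-hand side depends on $v$ only through $d$. Divided by $N_W(m)$, it tends to $dc=(1-\eta/2)dc_d$ as $m\to\infty$. The lemma now follows from (\ref{difference}).
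\end{proof}

\begin{proof}[Proof of Prop. \ref{centre}]
Fix $0<\eta<1$ with $\frac{1+\eta}{1-\eta}\,\sigma<t$. We construct by induction on $j\ge0$:
\begin{itemize}
\item subvarieties $X=Z_0\supsetneq\dots\supsetneq Z_j\ni x$, of dimensions $d_0>\dots>d_j$;
\item integers $m_i>0$ and rational numbers $r_i\ge0$, for $i<j$;
\item a valuation $v_j$ with centre $Z_j$, trivial if $j=0$ and of the form $\ord_{E_j}$ otherwise.
\end{itemize}
Write $\bb_i$, $S_i$, $h_i$, $N_i$ for $\bb_{Z_i,m_i}$, $S_{Z_i,m_i}$, $h_{Z_i}(m_i)$, $N_{Z_i}(m_i)$. We require that:
\begin{enumerate}
\item[(a)] for $i<j$, the integer $m_i$ satisfies Lemma \ref{key} for $W=Z_i$, the subspace $I_{m_i}(Z_i)$ is a step of $v_j$, and $m_ih_i/N_i-1\le(1+\eta)d_i$;
\item[(b)] $(X,B,\prod_{i<j}\bb_i(F_i)^{r_i})$ is lc at $x$ for all flags $F_i$ of $V_{m_i}$ adapted to $v_j$;
\item[(c)] $A_B(v_j)=\sum_{i<j}r_iS_i(v_j)$;
\item[(d)] $(1-\eta)\,c_{d_i}\,(r_0+\dots+r_i)\le1$ for $i<j$.
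\end{enumerate}
These conditions hold for $j=0$. Assume that they hold for some $j$ with $d_j>0$.
\smallskip

{\em Step 1: choice of $m_j$ and $r_j$.}
Choose $m_j$ so large that Lemma \ref{key} holds for $W=Z_j$, the base locus of $I_{m_j}(Z_j)$ is $Z_j$, $h_j\ge2$, and $m_jh_j/N_j-1\le(1+\eta)d_j$. The last condition can be met by (\ref{hilbert}). The largest proper step of $v_j$ in $V_{m_j}$ is $\{v_j>0\}=I_{m_j}(Z_j)$, so $S_j(v_j)=0$.

Let $T$ be the set of tuples $F=(F_0,\dots,F_j)$, where $F_i$ is a flag of $V_{m_i}$ adapted to $v_j$. It is a product of flag varieties. For $F\in T$ and $k<h_j$ we have $F_j^k\supsetneq I_{m_j}(Z_j)$. Hence the zero locus of $\bb_j(F_j)$ is a proper closed subset of $Z_j$.

Let $r(F)$ be the log canonical threshold at $x$ of $\bb_j(F_j)$ with respect to the triple in (b). It is finite for some $F$, because we may take for $F_j^1$ the space of functions vanishing at $x$. By Theorem \ref{semi} (ii), $r_j:=\min_{F\in T}r(F)$ exists and is rational. Set
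$$\mathfrak c(F):=\prod_{i\le j}\bb_i(F_i)^{r_i}.$$
Then $(X,B,\mathfrak c(F))$ is lc at $x$ for every $F\in T$.
\smallskip

{\em Step 2: the bound on $r_0+\dots+r_j$.}
Since $T$ is complete, Theorem \ref{semi} (i) gives a Zariski open set $U\ni x$ on which $(X,B,\mathfrak c(F))$ is lc for all $F\in T$. Let $v_\eps$ be a general perturbation of $v_j$, centred at a point of $Z_j\cap U$, with $\eps$ small. Flags adapted to $v_\eps$ are adapted to $v_j$, so they define a point of $T$. By (\ref{discrepancy}), (\ref{adapted}), Lemma \ref{key} and (c),
\begin{align*}
A_B(v_j)+\eps d_j=A_B(v_\eps)&\ge\sum_{i\le j}r_iS_i(v_\eps)\\
&\ge A_B(v_j)+\eps(1-\eta)\,d_j\,c_{d_j}\sum_{i\le j}r_i.
\end{align*}
This proves (d) for $i=j$.
\smallskip

{\em Step 3: choice of $Z_{j+1}$ and $v_{j+1}$.}
Take $F\in T$ with $r(F)=r_j$. There is an lc place $G$ of $(X,B,\mathfrak c(F))$ whose centre contains $x$ and such that $\ord_G(\bb_j(F_j))>0$. Let $Z_{j+1}$ be its centre. By Step 1, $Z_{j+1}\subsetneq Z_j$.

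We claim that there is an lc place $v_{j+1}$ with centre $Z_{j+1}$ such that every step of $v_j$ in $V_{m_0},\dots,V_{m_j}$ is a step of $v_{j+1}$. If $j=0$, take $\ord_G$. If $j>0$, then $E_j$ is an lc place of $(X,B,\mathfrak c(F))$ by (c) and (\ref{adapted}). Replace the base ideals by general divisors and apply Theorem \ref{strata} on a neighbourhood of $x$. We get a dlt model $(Y,B_Y)$ and an lc centre $S\subsetneq E_j$ that dominates $Z_{j+1}$. At the generic point of $S$, the variety $Y$ is smooth and $B_Y$ is the reduced divisor $\{wz_1\cdots z_e=0\}$, for regular parameters with $E_j=\{w=0\}$. The corresponding perturbations $v_\eps$ of $v_j$ are lc places with centre $Z_{j+1}$. By (\ref{perturb}), we may take for $v_{j+1}$ a multiple of $v_\eps$ with $\eps$ small. This proves the claim.

By the claim, (a) holds for $j+1$. Tuples of flags adapted to $v_{j+1}$ belong to $T$, so (b) holds too. Finally, by (\ref{adapted}) and (b),
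$$A_B(v_{j+1})=v_{j+1}(\mathfrak c(F))\le\sum_{i\le j}r_iS_i(v_{j+1})\le A_B(v_{j+1}),$$
which is (c). This completes the induction.
\smallskip

{\em Step 4: the divisor $D$.}
The construction stops at an index $J$ with $Z_J=\{x\}$. Put $v:=v_J$. For each $i<J$, choose a basis $f_0,f_1,\dots$ of $V_{m_i}$ such that every step of $v$ and every $V_k\subseteq V_{m_i}$ is spanned by part of it; such a basis exists for any two filtrations of a vector space. Order it by increasing value of $v$ and, for equal values, by decreasing degree. The flag $F_i^k:=\langle f_k,f_{k+1},\dots\rangle$ is adapted to $v$, and $F_i^{h_i}=I_{m_i}(Z_i)$ by (a). So, for $p\le m_i$, exactly $h_{Z_i}(p)$ of the functions $f_0,\dots,f_{h_i-1}$ have degree $\le p$. It follows that
\begin{equation}\label{degrees}
\sum_{k<h_i}\deg f_k=m_ih_i-N_i.
\end{equation}

In $\prod_{i<J}\bb_i(F_i)^{r_i}$, replace each $\bb(F_i^k)$ by the average of the divisors of sufficiently many general $g\in F_i^k$. By (b) and (c), we get a $\Q$-divisor $\Delta$ such that $(X,B+\Delta)$ is lc at $x$ and $v$ is an lc place.

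For each of these $g\in F^k_i$, let $g'$ be obtained from the expansion of $g$ in the basis by deleting the terms of value $>v(f_k)$. Then
$$v(g-g')>v(g)\quad\text{and}\quad\deg g'\le\deg f_k.$$
Define $\Delta'$ in the same way as $\Delta$, using the divisor of $g'$ in $|(\deg f_k)L|$ in place of the divisor of $g$. Let $M>0$ clear all denominators, and apply Theorem \ref{initial} to the local equations of $M(B+\Delta)$ and $M(B+\Delta')$ formed from the $g$ and the $g'$. We conclude that $(X,B+\Delta')$ is lc at $x$. Since $v(\Delta')=v(\Delta)$, the valuation $v$ is still an lc place.

By (\ref{degrees}), $\Delta'\sim_{\Q}t'L$ with $t'=\sum_{i<J}r_i(m_ih_i/N_i-1)$. Using (a), summation by parts, (d) and the monotonicity of the $c_d$, we get
\begin{align*}
t'&\le(1+\eta)\sum_{i<J}d_ir_i=(1+\eta)\sum_{i<J}(d_i-d_{i+1})(r_0+\dots+r_i)\\
&\le\frac{1+\eta}{1-\eta}\sum_{i<J}\frac{d_i-d_{i+1}}{c_{d_i}}\le\frac{1+\eta}{1-\eta}\,\sigma<t.
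\end{align*}
As $x\notin H$, the divisor $D:=\Delta'+(t-t')H$ has the required properties.
\end{proof}

\begin{proof}[Proof of Thm. \ref{main}]
We use the following standard remark. Let $\Delta$ be effective, with $L-\Delta$ ample, and suppose that $(X,\Delta)$ is lc at $x$ with lc centre $\{x\}$. Then $K_X+L$ has a section that is nonzero at $x$; if $(X,\Delta)$ is not lc at a point $y$, the section can be chosen to vanish at $y$. Indeed, let $H_x$ be a general hyperplane section through $x$ and let $0<\eps\ll\delta\ll1$. The zero locus of the multiplier ideal $\mathcal J$ of $(1-\eps)\Delta+\delta H_x$ has $x$ as an isolated point, and it contains $y$. By Nadel vanishing (\cite[Thm. 9.4.8]{La}), $H^1(X,\mathcal O_X(K_X+L)\otimes\mathcal J)=0$, and the remark follows.

Let $x$ and $y$ be good points. By Nakamaye's theorem (\cite[Thm. 10.3.5]{La}), the augmented base locus of $L$ is the union of the subvarieties $Z$ with $L^{\dim Z}\cdot Z=0$, so it contains neither point. Write $L\sim_{\Q}A+G$, with $A$ ample, $G$ effective and $x,y\notin\operatorname{Supp}G$. For a small rational $\lambda>0$, the $\Q$-divisor $L':=(1-\lambda)L+\lambda A$ is ample and $L\sim_{\Q}L'+\lambda G$. The points $x,y$ are good for $L'$ with respect to the numbers $(1-\lambda)c_d$. Choose a rational $t>\sigma/(1-\lambda)$, with $t<1$ in case (i) and $t<1/2$ in case (ii).

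Let $D\sim_{\Q}tL'$ be given by Proposition \ref{centre} for the point $x$ and $B=0$. The remark, applied to $\Delta=D+\lambda G$, proves (i).

For (ii), let $x\ne y$. If $(X,D)$ is not lc at $y$, the same $\Delta$ gives a section that vanishes at $y$ and not at $x$. Otherwise, put $B:=(1-\eps)D+\delta H_x$, with $0<\eps\ll\delta\ll1$. Then $(X,B)$ is klt at $y$ and not lc at $x$. Let $D'\sim_{\Q}tL'$ be given by Proposition \ref{centre} for $y$ and $B$, and set $\Delta:=B+D'+\lambda G$. Since $2t<1$, the divisor $L-\Delta$ is ample, and the remark gives a section that vanishes at $x$ and not at $y$. In view of (i), the two points are separated in both cases.

Finally, if the map given by $|K_X+L|$ is not birational, the pairs of distinct points with the same image contain an irreducible family dominating $X$ under both projections. If a very general point is good, a very general pair of this family consists of good points, a contradiction.
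\end{proof}

\section{Optimality}\label{examples}

The pair $X=\pp^n$, $L=\mathcal O(n)$ shows that Theorem \ref{main} (i) fails for $\sigma=1$. Weighted projective spaces provide examples for non-constant sequences.

\begin{prop}\label{toric}
Let $k_1\le\dots\le k_n$ be positive integers with $\sum1/k_i\ge1$. There are a smooth projective $n$-fold $X$ and a nef and big divisor $L$ such that $|K_X+L|=\emptyset$ and $L^d\cdot Z\ge k_1\cdots k_d$ for every $d$-dimensional subvariety $Z$ meeting a fixed dense open set. There is also a pair satisfying the same inequalities for which $K_X$ is ample and $|K_X+L|$ is not birational.
\end{prop}
\begin{proof}
Let $X$ be a projective toric resolution of the toric variety of the lattice simplex $P=\{a\in\R_{\ge0}^n:\sum a_i/k_i\le1\}$, and let $L$ be the nef and big divisor given by $P$. The dimension of $H^0(X,K_X+L)$ is the number of interior lattice points of $P$, and there are none.

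Suppose that $Z$ meets the torus. Choose $d$ coordinates $x_i$, $i\in I$, that are algebraically independent on $Z$. The sections $1$ and $x_i^{k_i}$, $i\in I$, of $L$ define a rational map $Z\dashrightarrow\pp^d$ of degree at least $\prod_{i\in I}k_i$. Since $L$ is nef, $L^d\cdot Z\ge k_1\cdots k_d$.

For the second example, take $M$ such that $M$ and $K_X+M$ are very ample, and let $\pi\colon X'\to X$ be the double cover branched on a smooth member of $|2M|$. Then $K_{X'}$ is ample and $\pi^*L$ satisfies the same inequalities. In the decomposition
$$H^0(K_{X'}+\pi^*L)=H^0(K_X+M+L)\oplus H^0(K_X+L)$$
the second summand is zero, so the adjoint map factors through $\pi$.
\end{proof}

\begin{cor}
Consider pairs $(X,L)$, with $L$ nef and big, whose very general point is good.
\begin{enumerate}
\item[(i)] Let $\ell_n:=1+\frac12+\dots+\frac1n$. In dimension $n$, the choice $c_d=3\ell_n\,d$ forces $|K_X+L|$ to be birational, while $c_d=\frac13\lfloor\ell_n\rfloor\,d$ does not even force it to be nonempty.
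\item[(ii)] Let $(\gamma_d)_{d\ge1}$ be a positive non-decreasing sequence such that $\gamma_d/d^2$ is non-increasing. There is a constant $C$ such that $c_d=C\gamma_d$ forces $|K_X+L|$ to be birational in every dimension if and only if $\sum1/\gamma_d<\infty$.
\end{enumerate}
\end{cor}
\begin{proof}
The positive statements follow from Theorem \ref{main} (ii). For the negative statement in (i), apply Proposition \ref{toric} with $k_i=\lfloor\ell_n\rfloor\,i$ and use $d!\ge(d/e)^d$.

In (ii), suppose that the series diverges. We may enlarge $C$ so that $c_1\ge1$. Put $k_i:=\lceil8c_i\rceil\le9c_i$. For $i\le d$ we have $c_i\ge(i/d)^2c_d$, hence
$$k_1\cdots k_d\ge8^d\,(d!/d^d)^2\,c_d^{\,d}\ge c_d^{\,d}.$$
Proposition \ref{toric} gives a counterexample as soon as $\sum_{d\le n}1/c_d\ge9$.
\end{proof}

\end{document}
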